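\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{op}{Open Problem}
\newtheorem*{conj}{Benedetti's Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\textbf{#1.}\enspace}

\begin{document}

\title[Birkhoff sections and closed magnetic geodesics]{Birkhoff sections and infinitely many closed magnetic geodesics on surfaces}
\author{Claude}
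\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed oriented surface of positive genus with Gaussian curvature $K>-c^2$ carries infinitely many closed curves of constant geodesic curvature $c>0$. The horocycle flow shows that the inequality is sharp. More generally, a nowhere vanishing magnetic field on such a surface has infinitely many closed orbits on every energy level on which all orbits have conjugate points, in particular whenever the magnetic curvature is positive. On the sphere the number of closed orbits is then two or infinite. The proof builds a Birkhoff section from the self-intersections of the orbits, and needs neither non-degeneracy nor a contact form. We also disprove Benedetti's conjecture that positive magnetic curvature on the sphere implies contact type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Open Problems and Main Results}

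A charge moving with speed $m$ on a surface, in a magnetic field of strength $B$, traces a curve of geodesic curvature $f=B/m$. Low energy thus corresponds to large $f$. The following problem goes back to Novikov \cite{Nov82} and Arnold \cite{Arn86}.

\begin{op}
Let $(\Sigma,g)$ be a closed oriented surface and $f$ a positive function on $\Sigma$. How many closed curves have geodesic curvature $f$?
\end{op}

In positive genus there are infinitely many at all sufficiently low energies, by Ginzburg--G\"urel \cite{GG09} for the torus and Ginzburg--G\"urel--Macarini \cite{GGM15} for higher genus. This cannot persist at all energies: for $K\equiv-1$ and $f\equiv1$ one obtains the horocycle flow, which has no closed orbit \cite{Gin96}. The two situations are distinguished by the \emph{magnetic curvature}
\[
\K(v)=K+f^2-df(Jv),\qquad |v|=1,
\]
where $J$ is the rotation by $\pi/2$. It is positive at low energy and vanishes identically for the horocycle flow.

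We answer the problem in the whole range $\K>0$, and in fact under a weaker hypothesis. Call a curve of geodesic curvature $f$ an \emph{$f$-curve}. Its Jacobi equation is
\begin{equation}\label{eq:jacobi}
u''+\K(\dot\gamma)\,u=0,
\end{equation}
and two zeros of a non-zero solution are \emph{conjugate points}. Our hypothesis is
\begin{equation}\label{C}
\text{every complete $f$-curve has a pair of conjugate points.}\tag{C}
\end{equation}
It follows from $\K>0$ by Sturm comparison. Throughout, $\Sigma$ is closed, connected and oriented, $g$ and $f>0$ are smooth, and iterates of a closed orbit are not counted as new orbits.

\begin{theorem}\label{thm:main}
If $\Sigma$ has positive genus and \eqref{C} holds, then there are infinitely many closed $f$-curves. In particular, if $c>0$ and $K>-c^2$, then there are infinitely many closed curves of constant geodesic curvature $c$.
\end{theorem}

In terms of $B$ and $m$, the theorem covers every speed with $m^2K+B^2-m|dB|>0$.

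It rests on a structural result, valid in every genus. Let $M$ be the unit tangent bundle and let $X$ generate the flow of $f$-curves on $M$. Let $L_0\subset M$ be the union of the closed orbits that are \emph{Alexandrov embedded}, that is, which bound an immersed disc on their left.

\begin{theorem}\label{thm:section}
Assume \eqref{C}. Then $L_0$ is compact, and the following hold.
\begin{enumerate}
\item There is a smooth map $\Theta:M\setminus L_0\to\R/\Z$ with $\inf X\Theta>0$.
\item If $L\supset L_0$ is a finite union of closed orbits, then the flow has a Birkhoff section with boundary in $L$. More precisely, the flow on the blow-up of $M$ along $L$ has a global cross-section.
\end{enumerate}
\end{theorem}

\begin{coro}\label{cor:sphere}
If $\Sigma$ is a sphere and \eqref{C} holds, then there are exactly two or infinitely many closed $f$-curves.
\end{coro}

Such conclusions are familiar for Reeb flows, so one may ask whether they come from a contact form. On the torus they cannot, since the twisted symplectic form is not exact on $M$. For the sphere there is the following conjecture.

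\begin{conj}[{\cite[Conjecture 1.2]{Ben16a}}]
For a nowhere vanishing magnetic field on $S^2$, every energy level with positive magnetic curvature is of contact type.
\end{conj}

\begin{theorem}\label{thm:noncontact}
There is a smooth rotationally symmetric metric on $S^2$ with $K>0$ such that the flow of curves of geodesic curvature $1$ is not of contact type. In particular, the conjecture is false.
\end{theorem}

\begin{rmk}
Magnetic flows on $S^2$ with exactly two closed orbits on a level were constructed in \cite{Ben16b}. We make no claim about levels on which \eqref{C} fails. We also do not control the homotopy classes of our orbits, whereas the low energy orbits of \cite{GGM15} are contractible in $\Sigma$.
\end{rmk}

\subsection{Backgrounds}

Finite lower bounds at low energy are due to Arnold \cite{Arn86} and Ginzburg \cite{Gin87}; see the survey \cite{Gin96}. Infinitely many orbits at low energy were obtained in \cite{GG09}, from the theorem of Franks--Handel \cite{FH03}, and in \cite{GGM15}, by contact homology. On the sphere, Benedetti \cite{Ben16a} proved the alternative ``two or infinitely many'' at low energy.

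At higher energies, Schneider used degree theory to find two Alexandrov embedded orbits on spheres with $K\ge0$ \cite{Sch12a}. He also found one such orbit in genus at least two when $K\ge-1$ and $f>1$ \cite{Sch12b}. Cheng--Zhou \cite{CZ21} and Assenza \cite{Ass24} obtained a closed orbit by min-max methods under positivity assumptions on the magnetic curvature. See \cite{ABM26} for a recent account of the existence problem. The multiplicity theorems of \cite{AMMP17,AABMT17} give infinitely many orbits for almost every energy in a certain range. They start from a local minimizer of the action, and \eqref{C} excludes such minimizers.

For Reeb flows in dimension three, the alternative ``two or infinitely many'' is proved in \cite{CGHHL23} when the first Chern class is torsion, and the recent preprint \cite{Reeb26} constructs Birkhoff sections in general. Without a contact form, Prasad \cite{Pra24} obtains two closed orbits on almost every compact regular level in $\R^4$. For geodesic flows, Birkhoff sections have been built with the curve shortening flow in \cite{CKMS22,AM24}. Those sections come from Birkhoff annuli, which rely on reversibility and are not available here.

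\subsection{Settings}

Curves are smooth and, unless they are evolving, have unit speed. A closed curve is regarded as a periodic map $\R\to\Sigma$. We write $N=J\dot\beta$ and $\nabla_{\dot\beta}\dot\beta=kN$. The flow of $X$ is denoted by $\phi_t$, and $\gamma_v$ is the $f$-curve with initial vector $v\in M$.

Let $\pi:M\to\Sigma$ be the projection and $\lambda$ the Liouville form. The closed $2$-form
\[
\omega=d\lambda-\pi^*(f\,dA)
\]
has kernel $\R X$, and $\lambda\wedge\omega$ is an invariant volume form. The periods of $\omega$ lie in $\Phi\Z$, where $\Phi=\int_\Sigma f\,dA$, and $\omega$ is exact unless $\Sigma$ is a torus. The flow is of \emph{contact type} if $\omega$ has a primitive $\alpha$ with $\alpha(X)$ nowhere zero.

\subsection{Basic Ideas of Seeking a Section}

A charge in a strong field runs along a trochoid, and its turns can be counted by counting the loops of the trochoid. We use this count at any energy, retaining only the loops that bound an immersed disc with a convex corner. Such a corner cannot sharpen to a cusp, because $f>0$. It can flatten only when the loop becomes a closed orbit. Away from $L_0$ the loops therefore vary smoothly with the orbit, and counting them defines $\Theta$.

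\subsection{Outline of Proof}

\begin{enumerate}
\item We bound the size of the loops. A large convex disc contains a long stable curve of prescribed curvature, which \eqref{C} forbids. Bounding lengths by stability or Morse index is a device of Bahri--Taimanov \cite{BT98}; see also \cite{GG09,Ass24}.
\item We show that every orbit outside $L_0$ has such loops. Otherwise we find a closed curve with $k\ge f$ and no such loop, and move it with velocity $(k-f)N$. As in Angenent's work \cite{Ang05}, the parabolic Sturm theorem controls self-intersections. The flow can then neither become singular nor converge, a contradiction.
\item We turn $\Theta$ into a Birkhoff section by the method of Schwartzman \cite{Sch57} and Fried \cite{Fri82}. We conclude with theorems of Le Calvez \cite{LC22} and Guih\'eneuf--Le Calvez--Passeggi \cite{GLP23} on surface homeomorphisms, much as one does for Reeb flows with a Birkhoff section.
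\end{enumerate}

\subsection{Organizations}

Sections \ref{sec:loops} and \ref{sec:flow} carry out the first two steps. Theorem \ref{thm:section} is proved in Section \ref{sec:section}, and Theorem \ref{thm:main} and Corollary \ref{cor:sphere} in Section \ref{sec:count}. Hypothesis \eqref{C} is in force in these four sections. Section \ref{sec:example} is independent of them and proves Theorem \ref{thm:noncontact}.

\section{Disc Loops and A Priori Estimates}\label{sec:loops}

This section introduces the loops to be counted and shows that they form a compact family.

\subsection{Some Preliminaries}

A \emph{loop} of a curve $\beta$ is a pair $(a,b)$ with $a<b$ and $\beta(a)=\beta(b)$. Its \emph{angle} $\theta$ is the oriented angle from $\dot\beta(b)$ to $\dot\beta(a)$.

\begin{defi}
A loop is a \emph{disc loop} if $\theta\in[0,\pi)$ and there is an orientation preserving immersion $F:D\to\Sigma$ of a closed disc, with one corner of interior angle $\pi-\theta$, whose positively oriented boundary is $\beta|_{[a,b]}$. A disc loop is a \emph{monogon} if $\theta>0$, and is \emph{flat} if $\theta=0$.
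\end{defi}

An $f$-curve has a flat disc loop exactly when its orbit lies in $L_0$. By attaching an outer collar to $D$, we see that
\begin{equation}\label{O}
\text{a loop that is $C^1$-close to a disc loop and has $\theta\ge0$ is a disc loop.}
\end{equation}
A monogon is a transverse crossing, so it persists under $C^1$-small perturbations of the curve.

\begin{lemma}\label{lem:osc}
There are $\ell,\eps_0>0$ with the following property. Let $v\in M$, and let $p,q$ be continuous on $[0,\ell]$ with $|p(t)|+|q(t)-\K(\phi_tv)|<\eps_0$. Then every non-zero solution of $u''+pu'+qu=0$ has at least two zeros in $(0,\ell)$.
\end{lemma}

\begin{proof}
The set of $v$ for which $\gamma_v$ has conjugate points in $(-n,n)$ is open. By \eqref{C} and compactness, it equals $M$ for some $n$. By Sturm's separation theorem, every solution of \eqref{eq:jacobi} then vanishes in every open interval of length $2n$. Take $\ell=4n$. The zeros are simple, so they persist under small perturbations, uniformly over $v\in M$ and normalized initial data.
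\end{proof}

Put $\kappa=\frac12\min f$. In normal coordinates, at distance $d$ from the center, the Euclidean curvature of a curve is $(1+O(d^2))k+O(d)$. Fix a small $r_0>0$ such that, in normal coordinates on any closed ball of radius $r_0$, curves with $k\ge\min f$ have Euclidean curvature at least $\kappa$.

\begin{lemma}\label{lem:convex}
Let $\Omega\subset\overline B_r\subset\R^2$ be compact and convex. Suppose that $\partial\Omega$ contains a smooth arc of curvature at least $\kappa$ joining $0$ to $\partial B_r$. Then, in a suitably rotated rectangle centered at $0$, the set $\Omega$ is the epigraph of a convex function. The size of the rectangle and a Lipschitz constant of the function depend only on $r$ and $\kappa$.
\end{lemma}

\begin{proof}
The chord of the arc has length $r$, and the arc rises to height at least $\kappa r^2/8$ above the midpoint of the chord. Hence $\Omega$ contains a triangle of area at least $\kappa r^3/16$ and perimeter at most $6r$. So it contains a disc $B(z,\rho)$ with $\rho=\kappa r^2/48$.

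An inner unit normal $\nu$ at $p\in\partial\Omega\cap B_{\rho/2}$ satisfies $\langle\nu,z-p\rangle\ge\rho$. Thus $\langle\nu,z/|z|\rangle\ge\rho/(2r)$. Take $z$ as the vertical direction, and take a rectangle in $B_{\rho/2}$ whose height is $2r/\rho$ times its width.
\end{proof}

\subsection{Compactness of Disc Loops}

\begin{prop}\label{prop:compact}
For each $\Lambda$ there is $C$ such that every disc loop with $f\le k\le\Lambda$ has length in $[1/C,C]$ and angle $\theta\le\pi-1/C$. If a sequence of such disc loops converges in $C^1$ to a loop of a curve, then the limit is a disc loop.
\end{prop}

\begin{proof}
Give $D$ the pulled back metric. The constants below depend only on $g$, $f$ and $\Lambda$.

\step{Step 1} \emph{The picture near the boundary.}
Choose $r\le r_0$ so small that arcs of length $10r$ with $|k|\le\Lambda$ are almost straight in normal coordinates. The loop is then longer than $10r$. From each $p\in\partial D$, one of the two directions along $\partial D$ gives an arc without corner whose image reaches $\partial B_r(F(p))$.

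Let $U$ be the component of $F^{-1}(\overline B_r(F(p)))$ containing $p$. With the Euclidean metric of the normal coordinates, $U$ is compact, connected and locally convex. Any two points of $U$ are joined by a shortest path, which is locally straight and so is mapped onto a segment. Hence $F|_U$ is injective with convex image, and Lemma \ref{lem:convex} applies to $F(U)$.

This gives $\theta\le\pi-1/C$. It also gives a uniform $\eps>0$ such that $F$ maps the $\eps$-ball of $D$ about $p$ bijectively onto the part of $B_\eps(F(p))$ on the left of the boundary arc through $p$. That arc is a uniformly Lipschitz graph.

\step{Step 2} \emph{Any two points $p,q\in\partial D$ are at distance at most $2\ell$ in $D$.}
Suppose not. Since $\partial D$ is strictly convex, a shortest path $\sigma$ from $p$ to $q$ is a geodesic that meets $\partial D$ only at its ends. It cuts off a disc $H$ bounded by $\sigma$ and by an arc $\sigma'\subset\partial D$ with no corner in its interior.

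Let $f'=(1-\eta)f$ with $\eta>0$ small. In a slight enlargement of $D$, minimize
\[
\operatorname{Per}(\Omega)-\int_\Omega f'\,dA\qquad\text{among sets of finite perimeter with}\quad D\setminus H\subset\Omega\subset D.
\]
The curvature of $\sigma$ is $0<f'$, and that of $\sigma'$ is at least $f>f'$. So both arcs are strict barriers. By the standard regularity theory \cite{Mag12} and the maximum principle, the boundary of a minimizer in $H\setminus\{p,q\}$ is a smooth $1$-manifold of finite length and curvature $f'$. It is disjoint from $\sigma$ and $\sigma'$ and separates them. One of its components therefore joins $p$ to $q$, and has length greater than $2\ell$.

Along this component the second variation gives $\int(u'^2-\K'u^2)\ge0$ for all compactly supported $u$, where $\K'$ is the magnetic curvature of $f'$. Hence the component has no pair of conjugate points. For small $\eta$, segments of $f'$-curves of length $\ell$ are uniformly close to segments of $f$-curves. This contradicts Lemma \ref{lem:osc}.

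\step{Step 3} \emph{The length bound.}
Shortest paths in $D$ are geodesics. By volume comparison, the ball of $D$ of radius $2\ell+\eps$ about a boundary point has bounded area. By Step 1, points spaced along $\partial D$ at a suitable uniform arclength distance are centers of disjoint balls of radius $\eps/2$, each of area at least $\eps^2/C$. By Step 2, these all lie in the large ball. So the length of $\partial D$ is bounded.

\step{Step 4} \emph{Limits.}
Let disc loops $\beta_n$, with discs $D_n$, converge to a loop $\beta$. Its angle lies in $[0,\pi)$. So there is an open annulus $A$, with a local isometry to $\Sigma$, in which $\beta$ lifts to an embedded core curve. For large $n$, the loop $\beta_n$ lifts to a nearby embedded curve in $A$.

By Step 1 there is $\rho>0$, independent of $n$, such that the $\rho$-neighborhood of $\partial D_n$ in $D_n$ is isometric to the left $\rho$-neighborhood of $\beta_n$ in $A$. Attach to $D_n$ the part of $A$ on the right of $\beta_n$. The result is an open disc immersed in $\Sigma$. For large $n$ it contains the lift of $\beta$ as a Jordan curve, and the region enclosed by this curve is the required disc.
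\end{proof}

In particular, $L_0$ is compact.

\section{Existence of Disc Loops via a Curvature Flow}\label{sec:flow}

We show that every closed curve with $k\ge f$ and $k\not\equiv f$ has a disc loop, and then transfer this to the invariant sets of $\phi_t$.

\subsection{Closed Curves without Disc Loops}

\begin{lemma}\label{lem:hairpin}
There is $\delta>0$ with the following property. If a closed curve $\beta$ with $k\ge f$ has no disc loop, then every arc of $\beta$ of length at most $\delta$ has total curvature at most $\pi-\delta$.
\end{lemma}

\begin{proof}
\step{Step 1} \emph{No loop of $\beta$ lies in a closed ball of radius $r_0$.}
Otherwise take a shortest such loop $(a_1,b_1)$, which is simple. Any simple loop in the ball has positive Euclidean curvature. It therefore bounds a disc on its left, and the interior angle at its corner is not zero. Since $\beta$ has no disc loop, this interior angle lies in $(\pi,2\pi]$.

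Let $\Omega_1$ be the closed disc bounded by $(a_1,b_1)$. As the corner is reflex, $\beta$ enters the interior of $\Omega_1$ just after time $b_1$. Let $b_2>b_1$ be the first later time with $\beta(b_2)\in\beta([a_1,b_2))$; it exists by periodicity. Let $a_2\in(a_1,b_2)$ satisfy $\beta(a_2)=\beta(b_2)$. The loop $(a_2,b_2)$ is simple and bounds a disc $\Omega_2\subset\Omega_1$.

If $a_2<b_1$, the corner of $\Omega_2$ is a smooth point of $\partial\Omega_1$. Its interior angle is then at most $\pi$, which is impossible. Hence $a_2\ge b_1$, and
\[
\beta([b_1,b_2])\cup\Omega_2\subset\operatorname{int}\Omega_1\cup\{\beta(b_1)\}.
\]
Repeat the argument with $\Omega_2$, and so on. The lengths of the loops of $\beta$ are bounded below, so $b_j\to\infty$. Thus $\beta([b_1,\infty))$ misses $\partial\Omega_1\setminus\{\beta(b_1)\}$, contradicting periodicity.

\step{Step 2} \emph{Conclusion.}
Take normal coordinates centered at a point of $\beta$. By Step 1, the maximal arc through this point in the open ball of radius $r_0$ is finite, and its closure is embedded. The part of the ball on its left is locally convex, hence convex. By Lemma \ref{lem:convex}, a subarc of uniform length about the center is a convex graph of uniformly bounded slope. Its Euclidean turning is thus uniformly less than $\pi$. On an arc of length $\delta$ starting at the center, the total geodesic curvature differs from the Euclidean turning by $O(\delta^2)$. The lemma follows for small $\delta$.
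\end{proof}

\subsection{The Flow}

Let $\beta_0$ be a closed curve with $k\ge f$ and $k\not\equiv f$. Let $\beta_t$, $0\le t<T$, be the maximal solution of
\begin{equation}\label{eq:flow}
\partial_t\beta=VN,\qquad V=k-f.
\end{equation}
It exists as long as $k$ stays bounded, and a bound on $k$ gives bounds on all its derivatives at positive times; see \cite{Ang90}. With $s$ the arclength,
\begin{equation}\label{eq:V}
\partial_tV=V_{ss}+\bigl(K+k^2-df(N)\bigr)V.
\end{equation}
By the strong maximum principle, $V>0$ for $t>0$.

We use Angenent's theorem \cite{Ang88} in the following form. Let $u$ solve
\begin{equation}\label{eq:linear}
u_t=A_2u_{xx}+A_1u_x+A_0u
\end{equation}
on a compact rectangle, with smooth coefficients and $A_2>0$. Suppose that $u\ne0$ on the lateral sides. Then the number of zeros of $u(\cdot,t)$ is finite after the initial time. If $u(\cdot,t_1)$ has a multiple zero, this number is strictly larger at any time before $t_1$ than at any time after $t_1$.

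\begin{lemma}\label{lem:nocreation}
If $\beta_0$ has no disc loop, then no $\beta_t$ has one.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:compact}, the set of times at which there is a disc loop is closed in $[0,T)$. Suppose that it has a least element $t_1>0$. A monogon would persist to earlier times, so $\beta_{t_1}$ has a flat disc loop $(a,b)$.

Use Fermi coordinates $(x,y)$ along $\beta_{t_1}$. For $t$ near $t_1$, the strands through $a$ and through $b$ are graphs $y=u_1(x,t)$ and $y=u_2(x,t)$ near $x=a$. Follow both strands for as long as they coincide at time $t_1$. This defines a maximal closed interval $I\ni a$, possibly a point, with both graphs defined near $I$.

The functions $u_1,u_2$ solve the same quasilinear parabolic equation, so $u=u_1-u_2$ solves an equation of the form \eqref{eq:linear}. A zero of $u$ near $I\times\{t_1\}$ with $u_x\ge0$ gives a loop with $\theta\ge0$. This loop is $C^1$-close to the flat disc loop, with its base point moved along $I$. By \eqref{O} and the choice of $t_1$,
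\begin{equation}\label{eq:sign}
u_x<0\quad\text{at every zero of $u$ near $I\times\{t_1\}$ with $t<t_1$.}
\end{equation}

If $I$ is unbounded, then $I=\R$ and $u$ is periodic in $x$. By \eqref{eq:sign}, $u$ has no zero for $t<t_1$. By the maximum principle it has none at $t_1$, a contradiction.

If $I$ is bounded, choose $x_-<x_+$ just outside $I$, one on each side, with $u(x_\pm,t_1)\ne0$. Restrict to times so near $t_1$ that $u(x_\pm,t)\ne0$. By \eqref{eq:sign} there is at most one zero in $[x_-,x_+]$ before $t_1$. Since $u(\cdot,t_1)$ has a multiple zero at $a$, Angenent's theorem shows that there is exactly one zero before $t_1$ and none after. But a single simple zero means that $u(x_\pm,t)$ have opposite signs, which forces a zero at all these times.
\end{proof}

\begin{theorem}\label{thm:loop}
Every closed curve with $k\ge f$ and $k\not\equiv f$ has a disc loop.
\end{theorem}

\begin{proof}
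Suppose that $\beta_0$ has none, and run \eqref{eq:flow}. By Lemma \ref{lem:nocreation}, Lemma \ref{lem:hairpin} applies to every $\beta_t$.

\step{Step 1} \emph{The curvature is bounded on $[0,T)$.}
Otherwise choose points and times $t_n$ at which $k$ takes values $Q_n\to\infty$, maximal among all times up to $t_n$. Rescale parabolically by $Q_n$ about these points. A subsequence converges to a complete solution of the planar curve shortening flow for $t\le0$. It has $0\le k\le1$, and $k=1$ somewhere at $t=0$.

Each time slice has total curvature at most $\pi-\delta$, so it is an entire graph of slope at most $\cot(\delta/2)$. By Ecker--Huisken \cite{EH89}, a graph with this slope bound at time $t_0$ satisfies $k^2\le C(\delta)/(t-t_0)$ at later times. Letting $t_0\to-\infty$ gives $k\equiv0$, a contradiction.

Thus $T=\infty$, and all derivatives of $k$ are bounded for $t\ge1$.

\step{Step 2} \emph{A limit.}
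The length of $\beta_t$ has derivative
\[
-\int kV\,ds\le-(\min f)\int V\,ds.
\]
It is therefore bounded above, and it is bounded below because $k$ is bounded. Hence $m(t)=\min_{\beta_t}V>0$ has infimum zero on $[1,\infty)$. Choose $t_n\to\infty$ with
\[
m(t_n)=\min_{[1,t_n]}m\longrightarrow0.
\]
A subsequence of the flows $\beta_{t_n+t}$ converges smoothly on compact time intervals. The limit has $V\ge0$, and $V$ vanishes somewhere at $t=0$. By the strong maximum principle, for $t\le0$ the limit is a stationary closed $f$-curve $\gamma$.

\step{Step 3} \emph{Instability of the limit.}
Let $\mu$ be the largest eigenvalue of $\partial_s^2+\K(\dot\gamma)$ on $\gamma$, with eigenfunction $w>0$. If $\mu\le0$, Sturm comparison with $w$ would exclude conjugate points on $\gamma$. So $\mu>0$.

Fix $\tau$ with $e^{\mu\tau/2}\min w\ge2\max w$. For large $n$, the function $e^{\mu t/2}w$, transplanted to $\beta_t$, is a subsolution of \eqref{eq:V} on $[t_n-\tau,t_n]$. Comparison gives
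\[
m(t_n)\ge2m(t_n-\tau)\ge2m(t_n)>0,
\]
which is absurd.
\end{proof}

\subsection{Disc Loops in Invariant Sets}

\begin{prop}\label{prop:invariant}
Every non-empty compact invariant set $Z\subset M$ contains a vector $v$ such that $\gamma_v$ has a disc loop.
\end{prop}

\begin{proof}
Choose a recurrent point $v_0\in Z$ and put $\gamma=\gamma_{v_0}$. We close up $\gamma$ by adding a small non-negative amount of curvature.

Let $u_1,u_2$ be a basis of solutions of \eqref{eq:jacobi} along $\gamma$. By Lemma \ref{lem:osc}, every non-zero solution changes sign on $(0,\ell)$. So the convex cone
\[
\Bigl\{\Bigl(\int hu_1,\int hu_2\Bigr):\ h\in C_c^\infty(0,\ell),\ h\ge0\Bigr\}
\]
lies in no closed half-plane, and hence equals $\R^2$. Choose $h_1,h_2,h_3\ge0$ whose images span $\R^2$ and add up to zero.

In Fermi coordinates along $\gamma$, consider the graph $y(x)$, $0\le x\le\ell$, with geodesic curvature $f+\sum a_ih_i(x)$ and initial data $\xi=(y,y')(0)$. Put $E(\xi,a)=(y,y')(\ell)$. The linearized equation at $(\xi,a)=0$ is $y''+\K y=\sum a_ih_i$. Hence $\partial_aE(0,0)$ is surjective, with kernel spanned by $(1,1,1)$. By the implicit function theorem, for all small $\xi$ and $\eps$ the equation $E=0$ has a solution
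\[
a=(\eps,\eps,\eps)+O(|\xi|+\eps^2).
\]

Fix a small $\eps>0$. By recurrence, at some time $T'>\ell$ the curve $\gamma$ crosses the transversal $\{x=0\}$ with data $\xi$ so small that all $a_i$ lie in $(0,2\eps)$. The corresponding graph and $\gamma|_{[\ell,T']}$ form a smooth closed curve. It satisfies $0\le k-f\le C\eps$ and $k\not\equiv f$, and its tangent vectors lie within $C\eps$ of $Z$.

By Theorem \ref{thm:loop} this curve has a disc loop. Let $\eps\to0$. By Proposition \ref{prop:compact}, a subsequence of these loops converges to a disc loop of an $f$-curve whose orbit lies in $Z$.
\end{proof}

\section{Construction of Birkhoff Sections}\label{sec:section}

We first show that monogons occur with bounded gaps along every orbit outside $L_0$. We then count them.

\subsection{The Circle-Valued Map}

\begin{lemma}\label{lem:gaps}
There is $R>0$ such that, for every $z\in M\setminus L_0$, the curve $\gamma_z$ has a monogon $(a,b)$ with $-R\le a\le0$.
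\end{lemma}

\begin{proof}
Let $v\in L_0$, and let $(0,T)$ be a flat disc loop of $\gamma_v$. For $z$ near $v$, the curve $\gamma_z$ is a small graph $y(x)$, $0\le x\le T+\ell$, in Fermi coordinates along $\gamma_v$. It solves a second order equation that is $T$-periodic in $x$ and whose linearization at $0$ is \eqref{eq:jacobi}. Therefore
\[
u(x)=y(x)-y(x+T)
\]
solves an equation as in Lemma \ref{lem:osc}.

If $u\equiv0$, then $z\in L_0$ by \eqref{O}. Otherwise $u$ has two consecutive simple zeros in $(0,\ell)$, and $u'>0$ at one of them. By \eqref{O}, this zero gives a monogon. So $L_0$ has an open neighborhood $U$ such that, for $z\in U\setminus L_0$, the curve $\gamma_z$ has a monogon with $|a|\le2\ell$.

Suppose that the lemma fails. After shifting along orbits, we find $z_n\notin L_0$ such that $\gamma_{z_n}$ has no monogon with $|a|\le n$. We may assume that $z_n\to z$. Monogons persist under perturbation, so $\gamma_z$ has none, and neither has any orbit in the orbit closure $Z$ of $z$. By Proposition \ref{prop:invariant}, $Z$ meets $L_0$. Hence $\phi_t(z)\in U$ for some $t$, and $\phi_t(z_n)\in U\setminus L_0$ for large $n$. This is a contradiction.
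\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:section}, Part (1)]
Choose a smooth non-decreasing function $\chi$ with $\chi=0$ on $(-\infty,-1]$, $\chi=1$ on $[R+1,\infty)$, and $\chi'\ge c_0>0$ on $[0,R]$. For $z\notin L_0$ define
\[
\Theta(z)=\sum_{(a,b)}\chi(-a)\pmod 1,
\]
where the sum is over the monogons of $\gamma_z$ with $-R-1\le a\le1$.

By Proposition \ref{prop:compact}, the disc loops of $\gamma_z$ with $a$ in a compact interval form a compact set. None of them is flat, since $z\notin L_0$. They are transverse crossings, so they are finite in number and move smoothly with $z$. The same proposition shows that no others appear for nearby $z$. A monogon that enters or leaves the range of summation changes the sum by an integer. Thus $\Theta$ is smooth.

Replacing $z$ by $\phi_t(z)$ replaces $a$ by $a-t$. Hence
\[
X\Theta=\sum_{(a,b)}\chi'(-a)\ge c_0
\]
by Lemma \ref{lem:gaps}.
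\end{proof}

\subsection{Behavior at the Binding}

Let $\widehat M$ be obtained from $M$ by replacing each orbit of $L$ with its torus of normal directions. This is a compact connected manifold with interior $M\setminus L$. The flow and the form $\omega$ extend smoothly to it, and the flow on each boundary torus is the suspension of a circle diffeomorphism.

The map $\Theta$ need not extend to $\widehat M$, and the orbits of $L$ may be degenerate. Recurrence takes the place of a local analysis near them.

\begin{proof}[Proof of Theorem \ref{thm:section}, Part (2)]
Choose a smooth closed $1$-form $\eta$ on $\widehat M$ such that $\eta=d\Theta+dG$ on $M\setminus L$, for some function $G$ on $M\setminus L$. Along an orbit segment of duration $t$ with both ends in a compact set $Y\subset M\setminus L$, we have
\begin{equation}\label{eq:segment}
\int\eta\ge c_0t-2\max_Y|G|.
\end{equation}

\step{Claim} \emph{Every ergodic invariant probability measure $\mu$ on $\widehat M$ satisfies $\int\eta(X)\,d\mu\ge c_0$.}

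If $\mu$ is carried by $M\setminus L$, apply \eqref{eq:segment} to a recurrent point that is generic for $\mu$.

Otherwise $\mu$ is carried by a boundary torus $\mathbb T$. Since $\eta$ is closed and a circle diffeomorphism has a single rotation number, the time averages of $\eta(X)$ converge uniformly on $\mathbb T$ to the constant $\bar\eta=\int\eta(X)\,d\mu$. Given $\eps>0$, there are therefore a closed collar $U$ of $\mathbb T$ and a constant $C$ such that
\begin{equation}\label{eq:collar}
\int\eta\le(\bar\eta+\eps)t+C
\end{equation}
along every orbit segment of duration $t$ contained in $U$.

The flow preserves a finite volume, so the points of $M\setminus L$ that are recurrent in both time directions are dense. Suppose that one of them has a half-orbit in $U$. Then let $Y$ be a compact neighborhood of this point in $U\setminus\mathbb T$. If there is no such point, let $Y$ be the inner boundary torus of $U$. In this case the orbits of recurrent points near $\mathbb T$ reach $Y$ in both time directions, and the time needed tends to infinity as the point approaches $\mathbb T$.

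In either case there are arbitrarily long orbit segments in $U$ with both ends in the fixed compact set $Y$. Comparing \eqref{eq:segment} with \eqref{eq:collar} gives $\bar\eta+\eps\ge c_0$. This proves the claim.

\smallskip
By the claim, for large $\tau$ the closed form
\[
\eta_\tau=\frac1\tau\int_0^\tau\phi_t^*\eta\,dt
\]
is positive on $X$ everywhere on $\widehat M$. Otherwise, averages over long orbit segments would converge to an invariant measure with $\int\eta(X)\,d\mu\le0$. The form $\eta_\tau$ is cohomologous to $\eta$, so it has integer periods. It is thus the differential of a fibration $\widehat M\to\R/\Z$ with fibers transverse to $X$. A component of a fiber is a global cross-section.
\end{proof}

\section{Existence of Infinitely Many Closed Orbits}\label{sec:count}

We need two results about a closed oriented surface $\overline S$ of genus at least two.

\begin{theorem}[Le Calvez {\cite[Theorem 1.3]{LC22}}]\label{thm:LC}
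Let $Q$ be an orientation preserving homeomorphism of $\overline S$ with no wandering points and finitely many periodic points. Then some power of $Q$ fixes all the periodic points and is isotopic to the identity relative to them.
\end{theorem}

\begin{theorem}[Guih\'eneuf--Le Calvez--Passeggi {\cite[Theorem A]{GLP23}}]\label{thm:GLP}
Let $Q$ be a homeomorphism of $\overline S$ that is isotopic to the identity and preserves a probability measure of full support. If the rotation vector of this measure is a real multiple of a class in $H_1(\overline S;\Z)$, then $Q$ has infinitely many periodic points.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:sphere}]
Suppose that there are finitely many closed orbits, and let $L$ be their union. We must show that $\Sigma$ is a sphere and that $L$ has two components.

By Theorem \ref{thm:section}, $\widehat M$ is the mapping torus of the return map $P$ of a compact connected oriented surface $S$. The map $P$ preserves $\omega|_S$, which is an area form of finite total area on the interior of $S$. By the choice of $L$,
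\begin{equation}\label{eq:noper}
\text{$P$ has no periodic point in the interior of $S$.}
\end{equation}

We first record a constraint on fluxes. Let $S'\to S$ be a finite covering, and let $Q$ be a lift of $P^q$ that is isotopic to the identity on the interior of $S'$. Under the isotopy, a closed curve $\beta$ in the interior sweeps out a cylinder from $\beta$ to $Q(\beta)$. Project this cylinder to $M$, and close it up with the flow lines that join the projection of $\beta$ to its image under $P^q$. We obtain a $2$-cycle in $M$, and $\omega$ vanishes on the part made of flow lines. Therefore
\begin{equation}\label{eq:flux}
\text{the area swept out by $\beta$ lies in $\Phi\Z$.}
\end{equation}

\step{Case 1} \emph{$\chi(S)<0$.}
Choose a finite covering $S'\to S$ of genus at least two. Passing to a further covering, we may assume that it corresponds to a characteristic subgroup, so that $P$ lifts. Collapse each boundary circle of $S'$ to a point. We obtain a homeomorphism of a closed surface $\overline S$, which preserves a finite measure of full support. By \eqref{eq:noper}, its periodic points are exactly the collapsed circles.

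By Theorem \ref{thm:LC}, a power $Q$ is isotopic to the identity relative to these points. So \eqref{eq:flux} applies to every closed curve $\beta$ that avoids them. By the duality between flux and rotation vector (see \cite{Fat80}), the area swept out by $\beta$ is, up to sign, the total area times the intersection number of $[\beta]$ with the rotation vector of the normalized measure. Such curves generate $H_1(\overline S;\Z)$. Hence the rotation vector is a real multiple of an integral class. Theorem \ref{thm:GLP} then gives infinitely many periodic points, a contradiction.

\step{Case 2} \emph{$S$ is a sphere or a disc.}
Then $P$ has an interior fixed point. This follows from the Lefschetz theorem for the sphere, and from Brouwer's translation theorem and the finiteness of the area for the disc. It contradicts \eqref{eq:noper}.

\step{Case 3} \emph{$S$ is a torus.}
Then $L=\emptyset$. Since $\int_S\omega\ne0$, the form $\omega$ is not exact, so $\Sigma$ is a torus and $M$ is a $3$-torus. As $b_1(M)=3$, the map $P$ acts trivially on $H_1(S)$ and is isotopic to the identity.

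The area of $S$ is $n\Phi$ for some integer $n\ge1$. By \eqref{eq:flux}, the fluxes of $P^n$ are integer multiples of the area of $S$. Hence $P^n$ is Hamiltonian, and it has a fixed point by the Conley--Zehnder theorem \cite{CZ83}. This contradicts \eqref{eq:noper}.

\step{Case 4} \emph{$S$ is an annulus.}
If $P$ exchanged the boundary circles, its Lefschetz number would be $2$, and it would have an interior fixed point. So $P$ preserves them, and $\widehat M$ is the product of a torus with an interval. Thus $L$ has two components, and $M$ is a union of two solid tori. Then $\pi_1(M)$ is cyclic, and so is its quotient $\pi_1(\Sigma)$. Hence $\Sigma$ is a sphere.

\smallskip
Only Case 4 can occur, which proves both statements. For $f\equiv c$ we have $\K=K+c^2$, and this gives the last assertion of Theorem \ref{thm:main}.
\end{proof}

\section{A Convex Sphere Whose Magnetic Flow Is Not of Contact Type}\label{sec:example}

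We use the easy direction of McDuff's criterion \cite{McD87}, as in \cite{Ben16a}, and exhibit two invariant measures whose actions have opposite signs.

\begin{proof}[Proof of Theorem \ref{thm:noncontact}]
Consider the metric
\[
g=\frac{dz^2}{p(z)}+p(z)\,dx^2,\qquad z\in(z_-,z_+),\quad x\in\R/2\pi\eps\Z.
\]
It has $dA=dz\wedge dx$ and $K=-p''/2$. It extends smoothly to $S^2$ if $p$ is smooth on $[z_-,z_+]$, positive inside, and satisfies
\begin{equation}\label{eq:poles}
p(z_\pm)=0,\qquad p'(z_\pm)=\mp2/\eps.
\end{equation}
Let $\psi$ be the angle from $\partial_z$ to a unit vector. For $f\equiv1$ the flow is
\[
\dot z=\sqrt p\cos\psi,\qquad \dot x=\frac{\sin\psi}{\sqrt p},\qquad \dot\psi=1-\frac{p'}{2\sqrt p}\sin\psi,
\]
and $z-\sqrt p\sin\psi$ is a first integral.

\step{Step 1} \emph{A drifting orbit.}
On $[-2,2]$ put $p=1+\delta q$, where $q(z)=100z-9z^2-z^3$ and $\delta>0$ is small. On this interval $p'>0$, $p''<0$ and $\dot\psi>0$.

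Consider an orbit in this band on which the first integral vanishes. With $u=\sin\psi$, it satisfies
\[
z=z(u)=u+\tfrac\delta2\,u\,q(u)+O(\delta^2)\quad\text{in }C^1([-1,1]),
\]
and therefore
\[
\frac{dx}{d\psi}=\frac{u\,z'(u)}{p}=u+\tfrac\delta2\,u\bigl(uq'(u)-q(u)\bigr)+O(\delta^2).
\]
Here $uq'-q=-9u^2-2u^3$. While $\psi$ increases by $2\pi$, the coordinate $x$ changes by
\[
\Delta=-\delta\int_0^{2\pi}\sin^4\psi\,d\psi+O(\delta^2)=-\frac{3\pi}4\delta+O(\delta^2).
\]
Fix a small $\delta$ and put $\eps=-\Delta/4\pi>0$. The orbit then closes up after one turn of $\psi$. Call it $\gamma$, and let $T$ be its period.

\step{Step 2} \emph{Closing up the surface.}
Since $\delta$ is small, $0<p'(-2)<2/\eps$. So $p$ extends to the left, with $p''<0$, up to a point $z_-$ at which \eqref{eq:poles} holds. Fix this extension. Since $p'(2)>0$, for every sufficiently large $z_+$ the function $p$ also extends to $[2,z_+]$ with $p''<0$ and \eqref{eq:poles}. We obtain spheres with $K>0$, all containing the same orbit $\gamma$.

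\step{Step 3} \emph{The actions.}
Put $z_*=(z_++z_-)/2$ and $b=\eps(z_+-z_-)/2$. The connection form $\Psi=d\psi+\frac12p'\,dx$ is smooth on $M$, and $\Psi(X)=1$. The form
\[
\vartheta=\bigl(z-z_*+\tfrac b2p'\bigr)dx
\]
is smooth on $S^2$, because its coefficient vanishes at $z_\pm$ by \eqref{eq:poles}. Hence
\[
\alpha=\lambda-\pi^*\vartheta+b\Psi=\lambda-(z-z_*)\,dx+b\,d\psi
\]
is a smooth primitive of $\omega$ on $M$.

At $v\in M$ we have $\alpha(X)=1+b-\vartheta(v)$. Its Liouville average is $1+b>0$. On the other hand,
\[
\int_\gamma\alpha=T-\int_\gamma z\,dx+z_*\Delta+2\pi b=T-\int_\gamma z\,dx-3\pi\eps z_--\pi\eps z_+.
\]
Only the last term depends on $z_+$, so this is negative when $z_+$ is large.

Since $H^1(M;\R)=0$, any other primitive of $\omega$ differs from $\alpha$ by an exact form, and has the same two averages. Every primitive thus takes both signs on $X$. The flow is not of contact type, although $\K=K+1>0$.
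\end{proof}

\end{document}
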